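\documentclass[10pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[utf8]{inputenc}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}

\newcommand{\spa}{\medskip}
\newcommand{\stack}[1]{\cite[\href{https://stacks.math.columbia.edu/tag/#1}{Tag #1}]{Stacks}}
\newcommand{\mr}[1]{{\mathrm{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\Spec}{\mr{Spec}}
\newcommand{\Hom}{\mr{Hom}}
\newcommand{\Ker}{\mr{Ker}}
\newcommand{\GL}{\mr{GL}}
\newcommand{\BT}{\mr{BT}}
\newcommand{\DC}{\mr{DC}}
\newcommand{\tR}{\widetilde{R}}

\newtheorem{theo}[subsubsection]{Theorem}
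\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}
\newtheorem{nota}[subsubsection]{Notation}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{section}

\begin{document}
\title{Crystalline Dieudonné theory up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the crystalline Dieudonné functor is an equivalence up to isogeny over every Noetherian scheme and over every reduced scheme of characteristic $p$. In the reduced case it is an equivalence up to a single Frobenius twist. This extends the full faithfulness theorems of de Jong and of Scholze--Weinstein. We also show that Grothendieck's classification of $p$-divisible groups by crystals fails over general bases, even up to isogeny: there is a non-zero homomorphism which induces zero on Dieudonné crystals, and there are non-isogenous $p$-divisible groups with isomorphic Dieudonné crystals.
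\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Main results}

Over a perfect field of characteristic $p>0$, a $p$-divisible group is determined by its Dieudonné module. Grothendieck proposed to extend this classification to an arbitrary $\Fp$-scheme $S$ by means of crystals \cite{Gro74}, and a functor
$$\D\colon \BT(S)^{\mr{op}}\to \DC(S)$$
from $p$-divisible groups to Dieudonné crystals was constructed in this generality in \cite{BBM82}. It is an equivalence over smooth varieties \cite{dJ95}, and it is fully faithful over excellent local complete intersections \cite{dJM99} and, more generally, over quasi-syntomic schemes \cite{ALB23}. For worse singularities this breaks down: Berthelot and Messing found that $\D$ is not full over $\Fp[x,y]/(x^2,xy,y^2)$ \cite{BM90}. There remains the problem of deciding whether the classification holds \textit{up to isogeny}. Full faithfulness up to isogeny was proved by de Jong for schemes of finite type over a field with a finite $p$-basis \cite{dJ95}, by Scholze and Weinstein for $f$-semiperfect rings \cite[Thm. A]{SW13}, and by Lau for iso-balanced semiperfect rings \cite{Lau18a}.

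\spa

In this article we give a positive answer for all Noetherian schemes and all reduced schemes, and a negative answer in general. The positive results rest on the following condition, which involves no finiteness.

\begin{defi}\label{Residually:d}
An $\Fp$-algebra is \textit{residually quasi-syntomic} if it embeds into a product of quasi-syntomic $\Fp$-algebras. An $\Fp$-scheme is residually quasi-syntomic if the coordinate rings of all its affine opens are.
\end{defi}

Every reduced scheme has this property, since a reduced ring embeds into a product of fields. We write $(-)^{(p)}$ for the pullback along the absolute Frobenius.

\begin{theo}[Theorem \ref{Main:t}]\label{IntroMain:t}
Let $S$ be a residually quasi-syntomic $\Fp$-scheme, for instance a reduced one.
\begin{itemize}
\item[\normalfont{(1)}] The functor $\D$ is faithful. For every morphism $v\colon \D(H)\to \D(G)$ of Dieudonné crystals, $v^{(p)}$ is induced by a homomorphism $G^{(p)}\to H^{(p)}$. In particular, $pv$ is induced by a homomorphism $G\to H$.
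\item[\normalfont{(2)}] For every Dieudonné crystal $\calM$ over $S$, there is a $p$-divisible group $G$ over $S$ with $\D(G)\simeq \calM^{(p)}$.
\end{itemize}
\end{theo}

The twist cannot be dropped, because the ring of Berthelot and Messing embeds into $\Fp[x]/(x^2)\times \Fp[y]/(y^2)$. Since a power of the Frobenius of a Noetherian scheme factors through its reduction, we obtain the following consequence, where the subscript $\Q$ means that the groups of morphisms are tensored with $\Q$.

\begin{coro}[Corollary \ref{Noetherian:c}]\label{IntroNoetherian:c}
If $S$ is a Noetherian or a reduced $\Fp$-scheme, then $\D$ induces an equivalence
$$\BT(S)_\Q^{\mr{op}}\iso \DC(S)_\Q.$$
\end{coro}

The same holds for $f$-semiperfect and iso-balanced rings (Example \ref{Semiperfect:e}), so that the three theorems recalled above become special cases of one statement. Some condition on the nilpotent elements is nevertheless needed.

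\begin{theo}[Theorems \ref{NotFaithful:t} and \ref{NotFull:t}]\label{IntroCounter:t}
For every prime $p$, there exist
\begin{itemize}
\item[\normalfont{(1)}] a semiperfect ring $R$ and a non-zero homomorphism $g\colon \Qp/\Zp\to \mu_{p^\infty}$ over $R$ with $\D(g)=0$;
\item[\normalfont{(2)}] an affine $\Fp$-scheme with two non-isogenous $p$-divisible groups whose Dieudonné crystals are isomorphic.
\end{itemize}
In general $\D$ is neither faithful nor full, even up to isogeny.
\end{theo}

There are by now classifications of $p$-divisible groups over singular bases by objects finer than crystals. Lau uses \textit{divided Dieudonné crystals} over $F$-finite and $F$-nilpotent schemes \cite{Lau18b}, and for $F$-finite Noetherian schemes Corollary \ref{IntroNoetherian:c} is close to his theorem. Gardner and Madapusi use \textit{prismatic $F$-gauges} over all $p$-adic bases \cite{GM24} (see also \cite{Mon24}); over singular rings these are objects of derived geometry. Our results measure what is lost when only the classical crystal is retained.

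\spa

The main input in the proof of Theorem \ref{IntroMain:t} is the theorem of Anschütz and Le Bras for quasi-regular semiperfect rings. As in \cite{dJM99} and \cite{Lau18b}, we first extract $p$-power roots to make the base semiperfect. We then write it as a coequaliser of quasi-regular semiperfect rings, in the spirit of the simplicial resolutions which underlie \cite{GM24}. A morphism of crystals lifts to the quasi-regular ring only up to an error term. We read this error as an extension of $p$-divisible groups, which splits over the original ring in two different ways, to any given precision. The difference of the two splittings is the homomorphism we are looking for.

\subsection{Further directions}
Our argument produces the homomorphism one truncation at a time, and Definition \ref{Residually:d} is used to show that the truncations are compatible. We do not know whether $\D$ is full up to isogeny over every semiperfect ring, nor whether it is essentially surjective up to isogeny over every affine scheme. Theorem \ref{IntroCounter:t} does not exclude either statement.

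\subsection*{Overview of the paper}
In \S\ref{sec:semiperfect} we study Dieudonné modules over semiperfect rings. We present the crystalline period ring of such a ring in terms of quasi-regular ones (Proposition \ref{Presentation:p}) and introduce models (Definition \ref{Model:d}). In \S\ref{sec:equivalence} we lift morphisms of Dieudonné modules to homomorphisms (Proposition \ref{Lifting:p}) and deduce Theorem \ref{Main:t} and Corollary \ref{Noetherian:c} by descent. In \S\ref{sec:counter} we construct the counterexamples (Theorems \ref{NotFaithful:t} and \ref{NotFull:t}).

\section{Dieudonné modules over semiperfect rings}\label{sec:semiperfect}
Over a semiperfect ring a crystal is a module over a single ring of periods. This ring is well behaved in the quasi-regular case, but in general it has $p$-torsion. After recalling what is known in the first case, we compute the kernel of a surjection of period rings (Lemma \ref{Kernel:l}) and show that, locally, every Dieudonné module comes from a quasi-regular ring (Lemma \ref{Models:l}). The prime $p$ is arbitrary throughout.

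\subsection{First definitions}
A \textit{Dieudonné crystal} over an $\Fp$-scheme $S$ is a finite locally free crystal $\calM$ on the big crystalline site of $S/\Zp$, with morphisms $F\colon \calM^{(p)}\to \calM$ and $V\colon \calM\to \calM^{(p)}$ such that $FV=p$ and $VF=p$. The contravariant functor $\D$ of \cite{BBM82} is additive, commutes with base change, and sends the Frobenius and the Verschiebung of a $p$-divisible group to $F$ and $V$. Every morphism $v$ of Dieudonné crystals satisfies
\begin{equation}\label{Twist:eq}
F\circ v^{(p)}\circ V=pv.
\end{equation}

\begin{nota}\label{Nota}
An $\Fp$-algebra $R$ is \textit{semiperfect} if its Frobenius is surjective. In this case $R^\flat$ is the perfect ring of sequences $s=(s_0,s_1,\dots)$ in $R$ with $s_{k+1}^p=s_k$, and $J_R$ is the kernel of the surjection $R^\flat\to R$, $s\mapsto s_0$. We write $\A(R)$ for $\A_{\mr{cris}}(R)$, the $p$-adic completion of the divided power envelope of $W(R^\flat)\to R$. We denote by $\varphi$ its Frobenius, by $I_R$ the kernel of $\A(R)\to R$, and by $\gamma_k$ the divided powers. The ideal $I_R$ lies in the Jacobson radical, since it is a nil ideal modulo $p$. Divided powers are always compatible with those of $p$.

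\spa

The ring $\A(R)/p^n$ is initial among the divided power thickenings of $R$-algebras in which $p^n=0$ (see \cite[Prop. 4.1.3]{SW13}). Hence a Dieudonné crystal over $R$ is the same as a \textit{Dieudonné module}: a finite projective $\A(R)$-module $M$ with linear maps $F\colon \varphi^*M\to M$ and $V\colon M\to \varphi^*M$ whose composites are equal to $p$. When $M$ has a given basis we identify $F$ and $V$ with their matrices, so that a morphism is a matrix $u$ with $uF_1=F_2\varphi(u)$ and $V_2u=\varphi(u)V_1$.
\end{nota}

\begin{cons}\label{Standard:c}
Let $\mu$ be a diagonal matrix of size $h$ with diagonal entries in $\{1,p\}$ and set $\mu'\coloneqq p\mu^{-1}$. To $Q\in \GL_h(\A(R))$ we attach two Dieudonné modules with underlying module $\A(R)^h$,
$$M(Q,\mu)\colon\ F=\mu Q,\ V=Q^{-1}\mu',\qquad\qquad N(Q,\mu)\colon\ F=Q\mu,\ V=\mu'Q^{-1}.$$
The matrix $Q$ defines an isomorphism $M(Q,\mu)^{(p)}\iso N(Q,\mu)$.
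\end{cons}

An $\Fp$-algebra $R$ is \textit{quasi-syntomic} if $L_{R/\Fp}$ has Tor-amplitude in $[-1,0]$. Fields and perfect rings are quasi-syntomic, and the class is stable under localisations, syntomic extensions, tensor products over $\Fp$, and filtered colimits. A ring which is both quasi-syntomic and semiperfect is \textit{quasi-regular semiperfect}, or \textit{qrsp}.

\begin{theo}[Bhatt--Morrow--Scholze, Anschütz--Le Bras]\label{ALB:t}
Let $R$ be a qrsp $\Fp$-algebra. Then $\A(R)$ is $p$-torsion free, the functor $\D$ is fully faithful over $R$, and every $N(Q,\mu)$ lies in its essential image.
\end{theo}
\begin{proof}
The first assertion is \cite[Thm. 8.14]{BMS19}. By \cite[Thms. 4.44 and 4.74]{ALB23}, the functor $\D$ is an anti-equivalence onto the category of admissible Dieudonné modules. The module $N(Q,\mu)$ is admissible because its Frobenius is given by a normal decomposition.
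\end{proof}

\subsection{Quasi-regular presentations}
We need generators for the kernel of a surjection of period rings. Their shape will allow us to deform each of them to zero over a qrsp ring.

\begin{lemm}\label{Kernel:l}
Let $\tR\to R$ be a morphism of semiperfect rings such that $\tR^\flat\to R^\flat$ and $J_{\tR}\to J_R$ are surjective, and let $\mathfrak{b}\coloneqq \Ker(\tR^\flat\to R^\flat)$. For every $n\geq 1$, the morphism $\A(\tR)/p^n\to \A(R)/p^n$ is surjective, and its kernel is generated by the elements
$$[b]\quad (b\in \mathfrak{b}),\qquad\qquad \gamma_k([c])\quad (c\in \mathfrak{b}\cap J_{\tR},\ k\geq 1).$$
\end{lemm}
\begin{proof}
Write $B\coloneqq \A(\tR)/p^n$, let $I\subseteq B$ be the divided power ideal, and let $\mathfrak{n}\subseteq B$ be the ideal generated by the listed elements. These elements vanish in $\A(R)/p^n$. Moreover,
$$B/(I+\mathfrak{n})=\tR^\flat/(J_{\tR}+\mathfrak{b})=R.$$
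Let $\mathfrak{a}\subseteq B$ be the image of the ideal $\{\sum_i p^i[b_i] : b_i\in \mathfrak{b}\}$ of $W(\tR^\flat)$, and let $\mathfrak{n}'\subseteq I$ be the ideal generated by $\mathfrak{a}I$ and the elements $\gamma_k([c])$. The identity $\gamma_k(ax)=a^k\gamma_k(x)$ shows that $\mathfrak{n}'$ is stable under the divided powers. Since $B$ is the sum of $I$ and the image of $W(\tR^\flat)$, we have $\mathfrak{n}=\mathfrak{a}+\mathfrak{n}'$. If $\sum_i p^i[b_i]$ lies in $I$, then $b_0\in \mathfrak{b}\cap J_{\tR}$, so that this element belongs to $\mathfrak{n}'$, because $p\in I$. We deduce that $\mathfrak{n}\cap I=\mathfrak{n}'$.

\spa

By \stack{07H2}, the divided powers descend to $B/\mathfrak{n}$, which is therefore a divided power thickening of $R$. The universal property gives a morphism $\A(R)/p^n\to B/\mathfrak{n}$. It is inverse to the natural one, by the uniqueness in the universal properties of $\A(R)/p^n$ and $B$.
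\end{proof}

\begin{prop}\label{Presentation:p}
Let $R_0\to R$ be a morphism of semiperfect rings with $R_0$ qrsp. There exist a factorisation $R_0\to \tR\to R$, an $\tR$-algebra $\tR_1$, and morphisms of $\tR$-algebras $d_0,d_1\colon \tR_1\to \tR$ with the following properties.
\begin{itemize}
\item[\normalfont{(1)}] The rings $\tR$ and $\tR_1$ are qrsp, and $d_0,d_1$ become equal after composition with $\tR\to R$.
\item[\normalfont{(2)}] The morphism $\A(\tR)\to \A(R)$ is surjective.
\item[\normalfont{(3)}] For every $n\geq 1$, each element of its kernel has the form $d_0(y)+p^ne'$, where $y\in \A(\tR_1)$ satisfies $d_1(y)=0$ and $e'\in \A(\tR)$.
\end{itemize}
\end{prop}
\begin{proof}
Set
$$\tR\coloneqq R_0\bigl[X_s^{1/p^\infty},Y_j^{1/p^\infty} : s\in R^\flat,\ j\in J_R\bigr]/(Y_j),$$
and map it to $R$ by $X_s^{1/p^k}\mapsto s_k$ and $Y_j^{1/p^k}\mapsto j_k$. The hypotheses of Lemma \ref{Kernel:l} hold, and (2) follows by $p$-completeness. With the notation of that lemma, set
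$$\tR_1\coloneqq \tR\bigl[Z_b^{1/p^\infty},T_c^{1/p^\infty} : b\in \mathfrak{b},\ c\in \mathfrak{b}\cap J_{\tR}\bigr]/(T_c).$$
Let $d_0$ send $Z_b^{1/p^k}$ to $b_k$ and $T_c^{1/p^k}$ to $c_k$, and let $d_1$ send all these elements to $0$. Both rings are semiperfect and are filtered colimits of syntomic $R_0$-algebras, and the components of an element of $\mathfrak{b}$ vanish in $R$. This gives (1).

\spa

We view $Z_b$ and $T_c$ as elements of $\tR_1^\flat$. The elements $[Z_b]$ and $\gamma_k([T_c])$ of $\A(\tR_1)$ are killed by $d_1$, and $d_0$ sends them to $[b]$ and $\gamma_k([c])$. As $d_0$ is surjective, $d_0(\Ker(d_1))$ is an ideal of $\A(\tR)$, and (3) follows from Lemma \ref{Kernel:l}.
\end{proof}

\subsection{Models}
Construction \ref{Standard:c} explains the Frobenius twist in our results. An arbitrary Dieudonné module is locally of the form $M(Q,\mu)$, whereas Theorem \ref{ALB:t} attaches a $p$-divisible group to $N(Q,\mu)$.

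\begin{lemm}\label{LocalForm:l}
Let $M$ be a Dieudonné module over a semiperfect ring $R$ and let $\mathfrak{p}\subseteq R$ be a prime. There exists $f\in R\setminus \mathfrak{p}$ such that the base change of $M$ to $R_f$ is isomorphic to some $M(Q,\mu)$.
\end{lemm}
\begin{proof}
The residue field $\kappa$ of $\mathfrak{p}$ is perfect and $\A(R)\to \kappa$ factors through $W(\kappa)$. Therefore, over $\kappa$, the kernel of $F$ is the image of $V$ and the kernel of $V$ is the image of $F$. Choose $t_1,\dots,t_d\in \varphi^*M$ and $l_1,\dots,l_{h-d}\in M$ which give bases of complements of these two kernels. Then $(Ft_i,l_j)$ is a basis of $M$ and $(t_i,Vl_j)$ is a basis of $\varphi^*M$ over $\kappa$. The same is true over some $R_f$, hence over $\A(R_f)$. Let $Q\colon \varphi^*M\iso M$ send $t_i$ to $Ft_i$ and $Vl_j$ to $l_j$, and let $\mu$ act by $1$ on the $Ft_i$ and by $p$ on the $l_j$. We have $F=\mu Q$ and $V=Q^{-1}\mu'$.
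\end{proof}

\begin{defi}\label{Model:d}
A \textit{model} of a Dieudonné module $M$ over a semiperfect ring $R$ consists of a morphism $R_0\to R$ with $R_0$ qrsp, a module $M(Q,\mu)$ over $R_0$, and an isomorphism between its base change to $R$ and $M$. The \textit{group of the model} is the base change to $R$ of the $p$-divisible group over $R_0$ with Dieudonné module $N(Q,\mu)$. If $G$ is this group, Construction \ref{Standard:c} provides an identification $\D(G)=M^{(p)}$.
\end{defi}

Models and their groups can be pulled back along any morphism of semiperfect rings.

\begin{lemm}\label{Models:l}
Let $R$ be a semiperfect ring. Locally for the Zariski topology of $\Spec(R)$, the following holds.
\begin{itemize}
\item[\normalfont{(1)}] Every Dieudonné module has a model.
\item[\normalfont{(2)}] For every $p$-divisible group $G$, the module $\D(G)$ has a model whose group is $G^{(p)}$, with the natural identification $\D(G^{(p)})=\D(G)^{(p)}$.
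\end{itemize}
\end{lemm}
\begin{proof}
For (1) we may assume $M=M(Q,\mu)$ by Lemma \ref{LocalForm:l}. Apply Proposition \ref{Presentation:p} to $\Fp\to R$ and lift $Q$ to a matrix over $\A(\tR)$. The image in $\tR$ of its determinant becomes a unit in $R$. After inverting this element of $\tR$, the lift is invertible and defines a model.

\spa

For (2) we use the standard fact that $G$ lifts to $R^\flat$. Indeed, the stacks of truncated Barsotti--Tate groups and the truncation morphisms between them are smooth and of finite presentation (\cite[Thm. 4.4]{Ill85}, \cite[\S 1]{Lau13}), so that $p$-divisible groups lift along surjections of rings with nil kernel. We can thus lift $G$ successively along the tower of Frobenius morphisms whose limit is $R^\flat$. Applying \stack{0D4B} to the coordinate rings of the truncations, we get a $p$-divisible group $G^\flat$ over $R^\flat$ which lifts $G$. By Lemma \ref{LocalForm:l}, the module $\D(G^\flat)$ is locally isomorphic to some $M(Q,\mu)$. The localisations of $R^\flat$ are perfect, hence qrsp, and over them $(G^\flat)^{(p)}$ has Dieudonné module $N(Q,\mu)$.
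\end{proof}

\section{The equivalence up to Frobenius}\label{sec:equivalence}
In this section we prove the positive results. We start with the coverings which reduce the problem to semiperfect rings. The central step is Proposition \ref{Lifting:p}, which lifts morphisms between Dieudonné modules with models. It gives both the homomorphisms in Theorem \ref{Main:t}(1) and the descent data needed for Theorem \ref{Main:t}(2).

\subsection{Root extensions}

\begin{defi}
A \textit{root extension} of a ring $R$ is an algebra of the form $R[X_i^{1/p^\infty} : i\in \Lambda]/(X_i-r_i)$, where $(r_i)_{i\in\Lambda}$ is a family of elements of $R$. A \textit{root covering} of an $\Fp$-scheme $S$ is a family $(S_i'\to S)$, where the $S_i$ form an affine open covering of $S$ and each $S_i'$ is the spectrum of a semiperfect root extension of $\Gamma(S_i,\mathcal{O})$.
\end{defi}

A root extension is a non-zero free module, if $R\neq 0$, and it is a filtered colimit of finite syntomic $R$-algebras. Root extensions are stable under base change and tensor product, and in characteristic $p$ they induce homeomorphisms on spectra. Taking the family of all the elements of an $\Fp$-algebra, we get a semiperfect root extension. Hence root coverings exist. They are fpqc coverings, and a Zariski refinement of a root covering by principal opens is again a root covering.

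\begin{lemm}\label{Residually:l}
Let $R$ be a residually quasi-syntomic $\Fp$-algebra. Then $R$ embeds into a product of qrsp rings, every root extension of $R$ is residually quasi-syntomic, and $\D$ is faithful over $R$.
\end{lemm}
\begin{proof}
A quasi-syntomic ring embeds into a semiperfect root extension, which is qrsp. Thus there is an embedding $R\hookrightarrow \prod_\lambda R_\lambda$ with each $R_\lambda$ qrsp. For every projective $R$-module $P$, the map
\begin{equation}\label{Embedding:eq}
P\to \prod_\lambda P\otimes_R R_\lambda
\end{equation}
is then injective. Taking for $P$ a root extension gives the second assertion. Taking the coordinate rings of the truncations of a $p$-divisible group, we see that a homomorphism over $R$ vanishes if it does so over each $R_\lambda$. The last assertion then follows from Theorem \ref{ALB:t}.
\end{proof}

\begin{lemm}\label{Descent:l}
Let $(S'_i\to S)$ be a root covering and let $\calM,\calN$ be Dieudonné crystals over $S$. The following diagram is an equaliser:
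$$\Hom_S(\calM,\calN)\to \prod_i\Hom_{S_i'}(\calM,\calN)\rightrightarrows \prod_{i,j}\Hom_{S_i'\times_SS_j'}(\calM,\calN).$$
\end{lemm}
\begin{proof}
It is enough to evaluate on the divided power thickenings $B\to C$ such that $\Spec(C)\to S$ factors through some $S_i$. The pullback of $S_i'$ to $C$ is a root extension of $C$. Lifting the elements which define it, we get a root extension $B'$ of $B$, to which the divided powers extend by flatness (\stack{07H1}). If $B''$ is a second such lift, for an index $j$, then $B'\otimes_BB''$ is a thickening over $S_i'\times_SS_j'$. By faithfully flat descent, a compatible family of morphisms therefore comes from a unique $B$-linear map $\calM(B)\to\calN(B)$, which does not depend on the choice of $B'$. These maps are functorial in $B$ and commute with $F$ and $V$, as this can be checked over $B'$.
\end{proof}

\subsection{Lifting morphisms}

\begin{prop}\label{Lifting:p}
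Let $R$ be semiperfect and residually quasi-syntomic. For $i=1,2$, let $M_i$ be a Dieudonné module over $R$ endowed with a model, and let $G_i$ be the group of this model. For every morphism $v\colon M_1\to M_2$, there exists a unique homomorphism $g\colon G_2\to G_1$ with $\D(g)=v^{(p)}$.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma \ref{Residually:l}. Let $M(Q_i,\mu_i)$ be the two models, with the bases ordered so that the entries $1$ of $\mu_i$ come first. Apply Proposition \ref{Presentation:p} to the tensor product over $\Fp$ of the two rings over which they are defined. We may then regard $Q_i$ as an invertible matrix over $\A(\tR)$, and $G_i$ as the base change of the $p$-divisible group over $\tR$ with Dieudonné module $N_i\coloneqq N(Q_i,\mu_i)$. We write $F_i\coloneqq Q_i\mu_i$. The matrix of $v^{(p)}$, as a morphism $N_1\to N_2$ over $R$, is
$$u\coloneqq Q_2\varphi(v)Q_1^{-1}.$$

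\spa

\textit{Step 1: the error term.} The compatibility of $v$ with $F$ and $V$ reads $v\mu_1=\mu_2u$ and $\mu_2'v=u\mu_1'$. Comparing the blocks, we find matrices $\alpha,\beta,\epsilon,\delta$ over $\A(R)$ with
$$u=\begin{pmatrix}\alpha&p\beta\\ \epsilon&\delta\end{pmatrix},\qquad v=\begin{pmatrix}\alpha&\beta\\ p\epsilon&\delta\end{pmatrix}.$$
No division by $p$ is involved here. Lift the four blocks to $\A(\tR)$ and define $\tilde{u}$ and $\tilde{v}$ by the same formulas, so that $\tilde{v}\mu_1=\mu_2\tilde{u}$. The matrix
$$e\coloneqq \tilde{u}-Q_2\varphi(\tilde{v})Q_1^{-1}$$
vanishes in $\A(R)$, and
\begin{equation}\label{Error:eq}
\tilde{u}F_1-F_2\varphi(\tilde{u})=\bigl(\tilde{u}Q_1-Q_2\varphi(\tilde{v})\bigr)\mu_1=eF_1.
\end{equation}

\spa

\textit{Step 2: extensions.} Let $B$ be a qrsp $\tR$-algebra and let $x$ be a matrix over $\A(B)$ of the same size as $e$. Let $E(x)$ be the Dieudonné module over $B$ with underlying module $N_1\oplus N_2$ and Frobenius
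$$\begin{pmatrix}F_1&0\\ xF_1&F_2\end{pmatrix}=\begin{pmatrix}Q_1&0\\ xQ_1&Q_2\end{pmatrix}\begin{pmatrix}\mu_1&0\\ 0&\mu_2\end{pmatrix}.$$
It is of the form $N(Q,\mu)$. By Theorem \ref{ALB:t} it is the Dieudonné module of a $p$-divisible group $H(x)$, whose formation commutes with morphisms of qrsp $\tR$-algebras. Over $\tR$ we have the following morphisms of Dieudonné modules, the last one thanks to \eqref{Error:eq}:
$$(1,0)\colon E(x)\to N_1,\qquad (0,1)\colon E(0)\to N_2,$$
$$\begin{pmatrix}1&0\\0&p^n\end{pmatrix}\colon E(x)\to E(p^nx),\qquad \begin{pmatrix}1&0\\ -\tilde{u}&1\end{pmatrix}\colon E(e)\iso E(0).$$
(Compatibility with $V$ is automatic, as $\A(\tR)$ is $p$-torsion free.) Each of them comes from a homomorphism of $p$-divisible groups over $\tR$.

\spa

Fix $n\geq 1$. By Proposition \ref{Presentation:p}(3), we can write $e=d_0(y)+p^ne'$ with $d_1(y)=0$. The group $H(y+p^ne')$ over $\tR_1$ pulls back to $H(e)$ along $d_0$ and to $H(p^ne')$ along $d_1$. Since $d_0$ and $d_1$ agree over $R$, we obtain an isomorphism $H(e)_R\iso H(p^ne')_R$, which induces the identity matrix on Dieudonné modules. Consider over $R$ the composite
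$$h\colon G_2\to H(0)\iso H(e)\iso H(p^ne')\to H(e'),$$
together with the homomorphism $\iota\colon G_1\to H(e')$ attached to the first projection. Multiplying the matrices, we get
\begin{equation}\label{Matrices:eq}
\D(h)=(-u,\,p^n),\qquad \D(\iota)=(1,\,0).
\end{equation}

\spa

\textit{Step 3: the truncations.} Choose an embedding $R\hookrightarrow\prod_\lambda R_\lambda$ with each $R_\lambda$ qrsp. By Theorem \ref{ALB:t}, over $R_\lambda$ we have $u=\D(g_\lambda)$ for a unique $g_\lambda\colon G_2\to G_1$, and $\D(h+\iota g_\lambda)=p^n\cdot(0,1)$. As $\A(R_\lambda)$ is $p$-torsion free, $(0,1)$ is a morphism of Dieudonné modules over $R_\lambda$. Hence $h+\iota g_\lambda$ is divisible by $p^n$, that is,
\begin{equation}\label{Fibres:eq}
h=-\iota g_\lambda\quad \text{on } G_2[p^n]\otimes_RR_\lambda.
\end{equation}
The map $\iota\colon G_1[p^n]\to H(e')[p^n]$ is a closed immersion. Indeed, this can be checked on geometric fibres, where it follows from the surjectivity of $\D(\iota)$ by classical Dieudonné theory. By \eqref{Fibres:eq}, the pullback along $h$ of the ideal of this closed immersion vanishes over each $R_\lambda$. It therefore vanishes over $R$, by the injectivity of \eqref{Embedding:eq} for the coordinate ring of $G_2[p^n]$. Thus $h=-\iota g_n$ on $G_2[p^n]$, for a homomorphism $g_n\colon G_2[p^n]\to G_1[p^n]$ whose base change to $R_\lambda$ is the restriction of $g_\lambda$.

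\spa

\textit{Step 4: passage to the limit.} The homomorphisms $g_\lambda$ do not depend on $n$. Using \eqref{Embedding:eq} again, the $g_n$ are compatible and define $g\colon G_2\to G_1$. For each $n$, the homomorphism $h+\iota g$ constructed at level $n$ kills $G_2[p^n]$, so that it is divisible by $p^n$. By \eqref{Matrices:eq} we get $\D(g)\equiv u \bmod p^n$. As $\A(R)$ is $p$-adically separated, $\D(g)=u$.
\end{proof}

\subsection{Descent}

\begin{theo}\label{Main:t}
Let $S$ be a residually quasi-syntomic $\Fp$-scheme.
\begin{itemize}
\item[\normalfont{(1)}] The functor $\D$ is faithful over $S$. For $G,H\in\BT(S)$ and every morphism $v\colon \D(H)\to \D(G)$, there exists a unique $g\colon G^{(p)}\to H^{(p)}$ with $\D(g)=v^{(p)}$. The cokernel of $\Hom(G,H)\to\Hom(\D(H),\D(G))$ is killed by $p$.
\item[\normalfont{(2)}] For every $\calM\in \DC(S)$, there exists $G\in \BT(S)$ with $\D(G)\simeq \calM^{(p)}$.
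\end{itemize}
\end{theo}
\begin{proof}
Let $(S_i'\to S)$ be a root covering. Over an affine open of $S_{i_0}\cap\dots\cap S_{i_k}$, the fibre product $S'_{i_0}\times_S\dots\times_SS'_{i_k}$ is the spectrum of a semiperfect root extension. By Lemma \ref{Residually:l}, this ring is residually quasi-syntomic, and $\D$ is faithful over $S$ and over all these fibre products.

\spa

For (1), by Lemma \ref{Models:l}(2) we can choose the covering so that $\D(G)$ and $\D(H)$ have models over each $S_i'$, with groups $G^{(p)}$ and $H^{(p)}$. Proposition \ref{Lifting:p} gives homomorphisms $g_i\colon G^{(p)}\to H^{(p)}$ over $S_i'$ with $\D(g_i)=v^{(p)}$. By faithfulness they agree over $S_i'\times_SS_j'$, so that they descend to a homomorphism $g$ over $S$. We have $\D(g)=v^{(p)}$ by Lemma \ref{Descent:l}. Composing $g$ with the Frobenius of $G$ and the Verschiebung of $H$, we get a homomorphism $G\to H$ which induces $pv$, thanks to \eqref{Twist:eq}.

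\spa

For (2), by Lemma \ref{Models:l}(1) we can choose the covering so that $\calM$ has a model over each $S_i'$. Let $G_i$ be its group. Over the preimage in $S_i'\times_SS_j'$ of an affine open of $S_i\cap S_j$, the crystal $\calM$ has two models. Applying Proposition \ref{Lifting:p} to the identity of $\calM$, we get a unique homomorphism $G_j\to G_i$ which induces the identity of $\calM^{(p)}$. By faithfulness these homomorphisms glue over $S_i'\times_SS_j'$, are isomorphisms, and satisfy the cocycle condition. Fpqc descent for the truncations yields a $p$-divisible group $G$ over $S$. The isomorphisms $\D(G_i)\iso \calM^{(p)}$ are compatible with the descent data, and they descend by Lemma \ref{Descent:l}.
\end{proof}

\subsection{Nilpotent thickenings}
A Frobenius twist does not see the elements killed by the Frobenius. At the cost of further twists, we can thus allow nilpotents of bounded order.

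\begin{theo}\label{Thickening:t}
Let $S$ be an $\Fp$-scheme with a residually quasi-syntomic closed subscheme $S_0$, whose ideal is killed by the $e$-th power of the Frobenius. Then $\D$ is faithful over $S$, its cokernel on each group of homomorphisms is killed by $p^{e+1}$, and for every $\calM\in\DC(S)$ the crystal $\calM^{(p^{e+1})}$ lies in its essential image. In particular, $\D\colon\BT(S)_\Q^{\mr{op}}\to \DC(S)_\Q$ is an equivalence.
\end{theo}
\begin{proof}
The $e$-th power of the Frobenius of $S$ factors as $S\xrightarrow{\rho}S_0\hookrightarrow S$. We apply Theorem \ref{Main:t} over $S_0$ and pull back along $\rho$. If $\D(g)=0$, this gives $g^{(p^e)}=0$, so that $p^eg=0$ and $g=0$. For a morphism $v\colon \D(H)\to\D(G)$, it shows that $v^{(p^{e+1})}$ is induced by a homomorphism, and so is $p^{e+1}v$ by \eqref{Twist:eq}. Finally, it shows that $\calM^{(p^{e+1})}$ is in the essential image. This crystal is isomorphic to $\calM$ in $\DC(S)_\Q$ via $F^{e+1}$.
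\end{proof}

\begin{coro}\label{Noetherian:c}
If $S$ is a Noetherian or a reduced $\Fp$-scheme, then $\D\colon\BT(S)_\Q^{\mr{op}}\to \DC(S)_\Q$ is an equivalence.
\end{coro}
\begin{proof}
Apply Theorem \ref{Thickening:t} with $S_0=S_{\mr{red}}$.
\end{proof}

\begin{exam}\label{Semiperfect:e}
Let $P$ be a perfect ring and let $J\subseteq P$ be an ideal. Suppose that there exists $r$ with $J^{rp^m}\subseteq \varphi^m(J)$ for all $m$, where $\varphi$ is the Frobenius of $P$. This holds if $J$ is generated by $r$ elements, and also if $J^p=\varphi(J)$. We claim that Theorem \ref{Thickening:t} applies to $S=\Spec(P/J)$ and $S_0=\Spec(P/\bar{J})$, where $\bar{J}$ is the integral closure of $J$.

\spa

For $y\in \bar{J}$ there exists $k$ with $y^{k+n}\in J^n$ for all $n$. Taking $n=rp^m$ with $p^m\geq k$ and extracting $p^m$-th roots, we get $y^{r+1}\in J$. Hence $\bar{J}/J$ is killed by a power of the Frobenius. By the valuative criterion for integral closure \cite[\S 6.8]{HS06}, the ring $P/\bar{J}$ embeds into a product of rings $\mathcal{O}/J\mathcal{O}$, with $\mathcal{O}$ a perfect valuation ring. Each factor is a filtered colimit of quotients of $\mathcal{O}$ by principal ideals, so that it is quasi-syntomic. Since integral closure commutes with localisation, the claim follows. The $f$-semiperfect rings of \cite{SW13} and the iso-balanced rings of \cite{Lau18a} have a quotient of the form $P/J$ by an ideal killed by a power of the Frobenius. Thus $\D$ is an equivalence up to isogeny over these rings as well.
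\end{exam}

\section{Counterexamples}\label{sec:counter}
We now show that the classification fails over general bases. Relations in a semiperfect ring $R$ can force unexpected relations in $\A(R)$, a phenomenon which goes back to Koblitz's example of an ideal with no divided powers \cite[\S 3]{BO78}. We use it to kill the Frobenius image of a prescribed Witt vector, by enlarging the ring (Proposition \ref{Killing:p}). This gives a homomorphism with zero crystal (Theorem \ref{NotFaithful:t}), from which we build two non-isogenous groups with the same crystal (Theorem \ref{NotFull:t}).

\subsection{Sums of Teichmüller representatives}
Fix $n\geq 1$ and set $m\coloneqq p^n-1$. Define $s_0,\dots,s_{n-1}\in \Z[u_1,\dots,u_m]$ by the identity
$$[u_1]+\dots+[u_m]=(s_0,\dots,s_{n-1})$$
in the ring of Witt vectors of length $n$. These polynomials have no constant term.

\begin{lemm}\label{Coefficient:l}
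The coefficient of $u_1\cdots u_m$ in $(s_0\cdots s_{n-1})^{p-1}$ is prime to $p$.
\end{lemm}
\begin{proof}
We compute in $\Q[u_1,\dots,u_m]/(u_1^2,\dots,u_m^2)$ and set $\sigma\coloneqq \sum_i u_i$. The ghost components of $\sum_i[u_i]$ are $(\sigma,0,\dots,0)$. Hence $s_k=c_k\sigma^{p^k}$, where $c_0=1$ and
$$p^kc_k=-\sum_{l<k}p^lc_l^{\,p^{k-l}}.$$
We claim that $v_p(c_k)=-\frac{p^k-1}{p-1}$. By induction, the term of index $l=k-t$ in the sum has valuation
$$k-\frac{p^k-1}{p-1}+\left(\frac{p^t-1}{p-1}-t\right).$$
The expression in brackets is zero for $t=1$ and positive for $t>1$, which proves the claim. Since $\sigma^m=m!\,u_1\cdots u_m$, the coefficient in the statement is $m!\prod_k c_k^{p-1}$. It is a $p$-adic unit because $v_p(m!)=\sum_{k<n}(p^k-1)$.
\end{proof}

\begin{cons}\label{Universal:c}
Consider the semiperfect rings
$$C_n\coloneqq \Fp\bigl[w_k^{1/p^\infty} : 0\leq k<n\bigr]/(w_k),\qquad D_n\coloneqq \Fp\bigl[a_{ij}^{1/p^\infty} : 1\leq i\leq m,\ 1\leq j\leq n\bigr]/(a_{ij}).$$
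We set $u_i\coloneqq a_{i1}\cdots a_{in}$ and define $C_n\to D_n$ by sending $w_k^{1/p^r}$ to $s_k(u_1^{1/p^r},\dots,u_m^{1/p^r})$.
\end{cons}

\begin{lemm}\label{Pure:l}
The morphism $C_n\to D_n$ is universally injective.
\end{lemm}
\begin{proof}
It is the filtered colimit, over $r\geq 1$, of morphisms isomorphic to
$$\Fp[w_k]/(w_k^{p^r})\to \Fp[a_{ij}]/(a_{ij}^{p^r}),\qquad w_k\mapsto s_k.$$
The source is self-injective, so that such a morphism splits as a map of modules as soon as it is injective. Injectivity can be tested on the generator $(w_0\cdots w_{n-1})^{p^r-1}$ of the socle. Writing $f\coloneqq s_0\cdots s_{n-1}$ and $\mathfrak{m}\coloneqq (a_{ij})\subseteq \Fp[a_{ij}]$, we have to prove that $f^{p^r-1}\notin \mathfrak{m}^{[p^r]}$.

\spa

For $r=1$ this follows from Lemma \ref{Coefficient:l}. We conclude by induction, as in Fedder's criterion \cite{Fed83}. If $f_r\coloneqq f^{p^r-1}$ is not in $\mathfrak{m}^{[p^r]}$, the flatness of the Frobenius gives
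$$\bigl(\mathfrak{m}^{[p^{r+1}]}:f_r^p\bigr)=\bigl(\mathfrak{m}^{[p^r]}:f_r\bigr)^{[p]}\subseteq \mathfrak{m}^{[p]}.$$
As $f^{p-1}\notin\mathfrak{m}^{[p]}$, the element $f_{r+1}=f^{p-1}f_r^p$ is not in $\mathfrak{m}^{[p^{r+1}]}$.
\end{proof}

\begin{prop}\label{Killing:p}
Let $R_0$ be a semiperfect ring and let $w\in W(R_0^\flat)$ be a Witt vector all of whose components lie in $J_{R_0}$. There exists an injective morphism of semiperfect rings $R_0\hookrightarrow R$ such that $\varphi(w)$ vanishes in $\A(R)$.
\end{prop}
\begin{proof}
The first $n$ components of $w$ define a morphism $C_n\to R_0$. Let $R$ be the tensor product over $R_0$ of the rings $R_0\otimes_{C_n}D_n$, for all $n\geq 1$. It is semiperfect, and $R_0\to R$ is injective by Lemma \ref{Pure:l}.

\spa

For each $n$, the morphism $D_n\to R$ provides elements $a_{ij}\in J_R$ such that
$$w\equiv \sum_{i=1}^m[a_{i1}]\cdots[a_{in}] \pmod{p^nW(R^\flat)}.$$
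In $\A(R)$ we have $\varphi([a_{ij}])=[a_{ij}]^p=p!\,\gamma_p([a_{ij}])$. Therefore $\varphi(w)\in p^n\A(R)$ for every $n$, and $\varphi(w)=0$.
\end{proof}

\subsection{A homomorphism with zero crystal}

\begin{theo}\label{NotFaithful:t}
There exist a semiperfect ring $R$ and a homomorphism $g\colon \Qp/\Zp\to\mu_{p^\infty}$ over $R$ such that $\D(g)=0$ and $p^kg\neq 0$ for every $k\geq 0$.
\end{theo}
\begin{proof}
Let $R_0\coloneqq \Fp[x^{1/p^\infty}]/(x)$, which is qrsp, and view $x$ as an element of $J_{R_0}$. Consider the Witt vector $w\coloneqq (x,x,x,\dots)=\sum_{i\geq 0}p^i[x^{1/p^i}]$ and the element
$$a\coloneqq w+\sum_{j\geq 1}\frac{(p^j)!}{p^j}\,\gamma_{p^j}([x])\in \A(R_0).$$
Since $\A(R_0)$ is $p$-torsion free and $a=\sum_{i\in\Z}p^i[x^{1/p^i}]$, we have $\varphi(a)=pa$. Moreover $a\neq 0$: it maps to $x$ in the thickening $\Fp[x^{1/p^\infty}]/(x^2)$ of $R_0$, endowed with the divided powers $\gamma_k=0$ for $k\geq 2$. The Dieudonné modules of $\Qp/\Zp$ and $\mu_{p^\infty}$ are free of rank one, with $F=1$ and $F=p$ respectively. Thus $a$ is a non-zero morphism $\D(\mu_{p^\infty})\to\D(\Qp/\Zp)$, and by Theorem \ref{ALB:t} it comes from a non-zero homomorphism $g_0\colon \Qp/\Zp\to\mu_{p^\infty}$ over $R_0$.

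\spa

Applying Proposition \ref{Killing:p} first to $w$ and then to $[x]$, we find a semiperfect ring $R\supseteq R_0$ such that $\varphi(w)$ and $\varphi([x])$ both vanish in $\A(R)$. As $\varphi$ commutes with the divided powers, we get $pa=\varphi(a)=0$ in $\A(R)$. Let $g$ be the base change of $pg_0$ to $R$. Then $\D(g)=0$. On the other hand, $g_0$ remains non-zero over $R$, and groups of homomorphisms between $p$-divisible groups are $p$-torsion free.
\end{proof}

\subsection{Non-isogenous groups with the same crystal}
An automorphism which is trivial on the crystal can be used to twist a $p$-divisible group along a loop, leaving the crystal unchanged.

\begin{theo}\label{NotFull:t}
There exist an affine $\Fp$-scheme $X$ and $p$-divisible groups $G,H$ over $X$ such that $\D(G)\simeq\D(H)$, but no homomorphism $H\to G$ is an isogeny on all geometric fibres. In particular, $G$ and $H$ are not isogenous and $\D$ is not full up to isogeny over $X$.
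\end{theo}
\begin{proof}
Let $R$ and $g$ be as in Theorem \ref{NotFaithful:t}, let $H\coloneqq \Qp/\Zp\oplus\mu_{p^\infty}$, and let $\alpha\coloneqq 1+g$, an automorphism of $H$ over $R$ with $\D(\alpha)=1$. We take
$$X\coloneqq \Spec\bigl(R[s,t]/(t(t-s^2+s))\bigr).$$
This is the union of the closed subschemes $Z_1=\{t=0\}$ and $Z_2=\{t=s^2-s\}$, each isomorphic to $\Spec(R[s])$, which meet at $s=0$ and $s=1$. The opens $U_0=\{s\neq 1\}$ and $U_1=\{s\neq 0\}$ cover $X$, and their intersection is the disjoint union of an open of $Z_1$ and an open of $Z_2$. Let $G$ be obtained by gluing $H_{U_0}$ to $H_{U_1}$, via the identity on the first piece and via $\alpha$ on the second. Since $\D(\alpha)=1$, we have $\D(G)\simeq\D(H)$.

\spa

Every endomorphism of $H$ over $R[s]$ is defined over $R$. Indeed, its diagonal entries are continuous functions with values in $\Zp$, and $R$ and $R[s]$ have the same idempotents. There is no non-zero homomorphism $\mu_{p^\infty}\to\Qp/\Zp$. The remaining entry is a compatible system of $p$-power roots of unity, all of which lie in $\bigcap_k R[s^{p^k}]=R$.

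\spa

A homomorphism $H\to G$ is given by endomorphisms $\beta_0$ and $\beta_1$ of $H$ over $U_0$ and $U_1$. Over $Z_1$ the endomorphisms $\beta_0$ and $\beta_1$ glue, and over $Z_2$ the endomorphisms $\alpha\beta_0$ and $\beta_1$ glue. We get in this way two endomorphisms $b_1,b_2$ of $H$ over $R$. Evaluating at $s=1$ gives $b_2=b_1$, and evaluating at $s=0$ gives $b_2=\alpha b_1$. Hence $g\circ c=0$, where $c$ is the endomorphism of $\Qp/\Zp$ induced by $b_1$. If the homomorphism were an isogeny on all geometric fibres, the continuous function $c\colon\Spec(R)\to\Zp$ would vanish nowhere, so that it would divide a power of $p$. This contradicts Theorem \ref{NotFaithful:t}. The last assertion follows, because a homomorphism which induces an isomorphism in $\DC(X)_\Q$ is an isogeny on all geometric fibres.
\end{proof}

\end{document}
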